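\documentclass[12pt]{amsart}

\title[On Levi-flat hypersurfaces]{On Levi-flat hypersurfaces of projective manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{thm}{{\sc Theorem}}[section]
\newtheorem{defn}[thm]{{\sc Definition}}
\newtheorem{claim}[thm]{{\sc Claim}}
\newtheorem{prob}[thm]{{\sc Problem}}
\newtheorem{cor}[thm]{{\sc Corollary}}
\newtheorem{defnthm}[thm]{{\sc Definition--Theorem}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{{\sc Remark}}
\newtheorem{say}[thm]{}

\newcommand{\dbar}{\bar{\partial}}
\newcommand{\ddbar}{i\partial\bar{\partial}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
 Let $X$ be a projective manifold of dimension at least three which
 contains a compact smooth Levi-flat hypersurface. We prove that some
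 non-zero real $(1,1)$-class of $X$ annihilates the class of a non-zero
 closed positive $(2,2)$-current. Consequently there is no such
 hypersurface if $b_2(X)=1$, or if $X$ is an irreducible symplectic
 manifold of dimension at least six.
\end{abstract}

\maketitle

\section{Introduction}

First we recall the notions of a {\itshape Levi-flat hypersurface} and of a
{\itshape foliation of codimension one}.

\begin{defn}
 Let $X$ be a complex manifold. A Levi-flat hypersurface of $X$ is a compact
 connected real hypersurface $M\subset X$ of class $C^\infty$, without
 boundary, such that the distribution $TM\cap iTM$ is integrable. The
 resulting foliation of $M$ by complex hypersurfaces is called the Levi
 foliation. We say that $M$ has an invariant measure if there is a non-zero
 locally finite positive measure on the transversals of this foliation which
 is invariant under holonomy.
\end{defn}

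\begin{defn}
 A foliation of codimension one on $X$ is given by a line bundle $N$ and a
 section $\xi\in H^0(X,\Omega^1_X\otimes N)$ such that $\xi\wedge d\xi=0$ and
 the zero set of $\xi$ has codimension at least two. We call $N$ its normal
 bundle. The foliation extends the Levi foliation of $M$ if $\xi$ has no zero
 on $M$ and $\ker\xi=TM\cap iTM$ along $M$.
\end{defn}

If a projective manifold fibres over a curve, the preimage of a general
small circle is Levi-flat. In the opposite direction, $\PP^n$ contains no
Levi-flat hypersurface for $n\ge3$. This is due to Lins Neto \cite{linsneto}
in the real analytic case and to Siu \cite{siu} in the smooth case. Both
proofs rely on the positive curvature of $\PP^n$, which makes the complement
of $M$ Stein and the normal bundle of the leaves positive. Neither property is
available a priori on, say, a hypersurface of large degree. It is natural to
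ask whether the cohomology of the ambient manifold is already an obstruction.

\begin{prob}\label{problem}
 Let $X$ be a projective manifold of dimension at least three. Can $X$
 contain a Levi-flat hypersurface if $b_2(X)=1$? In general, what does the
 existence of a Levi-flat hypersurface impose on the cohomology ring of $X$?
\end{prob}

We answer the first question in the negative, by finding a condition which
holds for every $X$. In place of curvature we use the Lyapunov exponent of the
Levi foliation. Its construction is due to Garnett and Candel, and its sign
was determined by Deroin and Kleptsyn.

\begin{defnthm}\label{lyapunov}
 {\rm \cite{garnett}, \cite{candel}, \cite[Theorem 1.1 and Theorem B]{dk}}

 Let $M$ be a compact manifold with a smooth foliation of real codimension
 one and a smooth Riemannian metric on the leaves. Let $\Delta$ be the
 Laplacian of the leaves. A probability measure $m$ on $M$ is called harmonic
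 if $\int\Delta f\,dm=0$ for every $f\in C^\infty(M)$.
\begin{enumerate}
 \item Harmonic measures exist. In a foliated box with transverse coordinate
       $t$, a harmonic measure has the form
       $\int h_t\,\mathrm{vol}_t\,d\mu(t)$, where $\mathrm{vol}_t$ is the
       volume of the plaque and $h_t$ is a positive harmonic function on it.
 \item Choose a metric on the normal line bundle of the foliation and write
       $|\partial/\partial t|=e^{\ell}$. Then $\Delta\ell$ is a globally
       defined function, and the Lyapunov exponent
       $$
        \lambda(m):=\int_M\Delta\ell\,dm
       $$
       does not depend on this metric.
 \item If the foliation has no invariant measure, then $\lambda(m)<0$ for
       every harmonic measure $m$.
\end{enumerate}
\end{defnthm}

Our main theorem reads as follows.

\begin{thm}\label{main}
 Let $X$ be a projective manifold of dimension at least three and $M$ a
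 Levi-flat hypersurface of $X$. Then there are a non-zero class
 $\alpha\in H^{1,1}(X,\RR)$ and a non-zero closed positive $(2,2)$-current $S$
 on $X$ such that
 $$
  \alpha\cup\{S\}=0\quad\text{in }H^6(X,\RR).
 $$
 If $M$ has no invariant measure, then more precisely:
\begin{enumerate}
 \item The Levi foliation extends to a foliation $(N,\xi)$ of $X$, and one
       can take $\alpha=c_1(N)$.
 \item One can take $S=v\wedge\bar v$, where $v$ is a closed square
       integrable holomorphic $2$-form on $X\setminus M$ with
       $\xi\wedge v=0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{nonexistence}
 Let $X$ be a projective manifold of dimension at least three.
\begin{enumerate}
 \item If $h^{1,1}(X)=1$, then $X$ contains no Levi-flat hypersurface.
 \item If $X$ has Picard number one, then every Levi-flat hypersurface of $X$
       has an invariant measure.
 \item If $X$ is an irreducible symplectic manifold of dimension at least
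       six, then $X$ contains no Levi-flat hypersurface.
\end{enumerate}
\end{cor}

\begin{remark}
 Assertion (1) covers all smooth complete intersections of dimension at least
 three in projective space. In these dimensions it also covers Fano manifolds
 and strict Calabi--Yau manifolds of Picard number one, and every compact
 K\"ahler manifold with $b_2=1$, since such a manifold is projective. The
 hypothesis of (1) cannot be weakened to that of (2), because a real subtorus
 of codimension one of any abelian variety is Levi-flat. In (3), irreducible
 symplectic means that $X$ is simply connected and $H^0(X,\Omega_X^2)$ is
 spanned by a symplectic form. The assertion fails for $K3$ surfaces, for
 instance for elliptic ones; see also \cite{lequen}. We do not decide the case
 of symplectic fourfolds, nor that of $\PP^2$.
\end{remark}

\begin{remark}
 The earlier generalizations of the theorem of Lins Neto and Siu assume some
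 positivity. Siu's proof applies to certain compact Hermitian symmetric
 spaces. On a compact K\"ahler manifold, Ohsawa \cite{ohsawa} excludes a real
 analytic $M$ whose complement has a plurisubharmonic exhaustion with three
 positive Levi eigenvalues near $M$. Brunella \cite{brunella}, Biard and
 Iordan \cite{biard} and Brinkschulte \cite{brinkschulte} exclude, in
 increasing generality, a normal bundle with positive curvature along the
 leaves. For a foliation which is given on the whole of $X$ and has ample
 normal bundle, every leaf accumulates on the singular set if $\dim X\ge3$.
 This was proved by Brunella and Perrone \cite{bp} when the Picard group is
 cyclic and by Adachi and Brinkschulte \cite{ab} in general. We refer to
 \cite{shafikov} for a survey. As far as we know, Problem \ref{problem} was
 open for hypersurfaces of large degree in $\PP^4$, even for real analytic
 $M$. On $\PP^n$ itself less regularity than $C^\infty$ suffices, and we do
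 not improve on this.
\end{remark}

\begin{remark}
 When $X$ is a surface and $M$ is real analytic, the extension statement in
 Theorem \ref{main} (1) is a theorem of Canales Gonz\'alez \cite{canales}, and
 Claim \ref{metric} follows her argument. She then shows that $X\setminus M$
 is strongly pseudoconvex. In higher dimension only the trace of the curvature
 is positive, and the complement need not be strongly pseudoconvex, as products
 show. We use the Hodge index theorem instead (Claim \ref{key}), in the form
 that orthogonal isotropic vectors are proportional. This principle is applied
 to the Beauville--Bogomolov--Fujiki form in \cite{matsushita}, and to harmonic
 currents of finite energy on surfaces by Forn{\ae}ss and Sibony \cite{fs}.
 Claim \ref{convergence} is an analogue of the convergence theorems for formal
 objects along a submanifold with positive normal bundle \cite{hirschowitz};
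 compare also the one-sided extension theorem of \cite{adachi}. Hodge theory on
 the complement of $M$ is used in \cite{ohsawa}, and the Bott connection plays
 a role similar to ours in \cite{ab}.
\end{remark}

\section{Proof of Theorem \ref{main}}

\begin{say}\label{invariant}
 Put $n=\dim X$ and fix a K\"ahler form $\omega$. Suppose first that $M$ has
 an invariant measure. Integration along the leaves gives a non-zero closed
 positive $(1,1)$-current $T_0$ supported on $M$. Its class $\alpha$ is
 non-zero, and it vanishes on $X\setminus M$. By the Thom isomorphism, $\alpha$
 is represented by the product of a closed $1$-form pulled back from $M$ and a
 Thom form of a tubular neighbourhood. (Both are twisted by the normal
 orientation if $M$ is one-sided.) A product of two $1$-forms has square zero,
 so $\alpha^2=0$. Thus $S=T_0\wedge\omega$ has the required property.

 From now on we assume that $M$ has no invariant measure. The leaves are
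 K\"ahler, so after multiplying $\Delta$ by a positive constant we have
 $$
  (\Delta f)\,\omega^{n-1}=\ddbar f\wedge\omega^{n-2}
 $$
 on each leaf. Let $\nu$ be the quotient of $TM$ by the tangent bundle of the
 leaves, and $N_M=\nu\otimes\CC$ the corresponding quotient of $TX|_M$.
 Locally the leaves are graphs $w=w(z,t)$ which are holomorphic in $z$. Hence
 $\partial/\partial t$ is a holomorphic section of $N_M$ on each plaque. The
 letter $C$ denotes constants which may change from line to line.
\end{say}

\begin{claim}\label{metric}
 There are a metric on $\nu$ and a constant $c>0$ such that
 $\Delta\ell\le-c$ on $M$.
\end{claim}

\begin{proof}
 Start with any metric. A change of metric adds to $\ell$ an arbitrary element
 of $C^\infty(M)$. If the claim fails, the affine subspace
 $\Delta\ell+\Delta C^\infty(M)$ of $C^0(M)$ does not meet the open cone of
 negative functions. By the Hahn--Banach theorem there is a probability
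 measure $m$ with $\int(\Delta\ell+\Delta f)\,dm\ge0$ for all $f$. Then $m$ is
 harmonic and $\lambda(m)\ge0$, contrary to Definition--Theorem
 \ref{lyapunov} (3).
\end{proof}

We fix this metric and extend it to a Hermitian metric on $N_M$. A holomorphic
section $\epsilon$ of $N_M$ without zeros on a plaque is a holomorphic multiple
of $\partial/\partial t$, so
\begin{equation}\label{trace}
 \Delta\log|\epsilon|\le-c.
\end{equation}

\begin{say}\label{taylor}
 We call a $C^\infty$ map on an open subset of $M$ a CR map if it is
 holomorphic on the leaves. Let $f$ be a CR function and
 $\zeta_1,\dots,\zeta_n$ holomorphic coordinates of $X$. On $M$ the forms
 $d\zeta_j$ are linearly independent and $df=\sum(D_jf)\,d\zeta_j$ for unique
 smooth functions $D_jf$. By $d^2f=0$ and Cartan's lemma, the $D_jf$ are CR
 and the operators $D_j$ commute. For $x\in M$ define the formal series
 $$
  \hat f_x=\sum_\beta D^\beta f(x)\,\frac{(\zeta-x)^\beta}{\beta!}.
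 $$
 Differentiating $\sum_{|\beta|\le k}D^\beta f(\zeta)(x'-\zeta)^\beta/\beta!$
 along a path in $M$ from $x$ to $x'$, we obtain
 $$
  f(x')-\sum_{|\beta|\le k}D^\beta f(x)\frac{(x'-x)^\beta}{\beta!}
  =\int_x^{x'}\sum_{|\beta|=k}\sum_j
   D_jD^\beta f(\zeta)\frac{(x'-\zeta)^\beta}{\beta!}\,d\zeta_j .
 $$
 We draw two consequences.

 First, $\hat f_x$ agrees with $f$ on $M$ to infinite order at $x$. This
 characterizes $\hat f_x$, since a non-zero holomorphic polynomial cannot
 vanish on the real hyperplane $T_xM$. So $\hat f_x$ is independent of the
 coordinates, and it is defined for CR maps to any complex manifold.

 Second, suppose that for all $x\in M$ near $x_0$ the series $\hat f_x$
 converges on the polydisc of a fixed radius $r$ about $x$, and is bounded
 there by a fixed constant. Then $|D^\beta f|\le C\beta!\,r^{-|\beta|}$ near
 $x_0$. For $x=x_0$ and $x'$ near $x_0$, the integral above is at most
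 $C(k+1)^{n+1}(2|x'-x_0|/r)^{k+1}$, which tends to zero. Hence $\hat f_{x_0}$
 is a holomorphic extension of $f$ to a neighbourhood of $x_0$.
\end{say}

\begin{claim}\label{convergence}
 Every CR map $g$ from $M$ to a complex manifold $Z$ extends holomorphically
 to a neighbourhood of $M$.
\end{claim}

\begin{proof}
 Let $P$ be the closed unit polydisc of $\CC^{n-1}$. We attach to each
 $x\in M$ holomorphic coordinates $(z,w)$ centred at $x$ and a chart of $Z$
 with the following properties, where $0<\rho<1$ is independent of $x$.
\begin{enumerate}
 \item[(a)] $P\times\{0\}$ lies in the leaf through $x$. The chart of $Z$
       contains the closed unit ball, and $g(P\times\{0\})$ lies in the ball
       of radius $1/2$.
 \item[(b)] The section $\partial/\partial w$ of $N_M$ has norm $1$ at $x$,
       and norm at most $\rho$ at the points $(z,0)$ with $z\in P$ and
       $|z_1|=1$.
\end{enumerate}
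 To construct them, we start from finite atlases. We translate $z$ and
 subtract from $w$ the function of $z$ whose graph is the plaque through $x$.
 By \eqref{trace}, after a unitary change of $z$ the function
 $u(z)=\log|\partial/\partial w|$ satisfies $u_{z_1\bar z_1}(0)\le-c'$, with
 $c'>0$ independent of $x$. Multiplying $w$ by the exponential of a quadratic
 polynomial in $z$, we remove the pluriharmonic terms of order at most two of
 $u$. Then
 $$
  u(0)=0,\qquad u(z_1,0,\dots,0)\le-c'|z_1|^2+C|z_1|^3 .
 $$
 It remains to rescale, so that $P$ corresponds to a small radius in $z_1$ and
 a much smaller radius in the other variables. These radii do not depend on
 $x$. The coordinates are defined on a fixed neighbourhood of $P\times\{0\}$,
 and all the coordinate changes and their inverses are bounded uniformly
 in $x$.

 In the charts attached to $x$, put $g_{x,j}(z)=D_w^jg(z,0)/j!$. These
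 functions are holomorphic near $P$, and the formal series of $g$ at any point
 of $P\times\{0\}$ is $\sum_jg_{x,j}(z)w^j$. The numbers
 $$
  K_j=\sup_{x\in M}\,\sup_{z\in P}|g_{x,j}(z)|,\qquad
  R_k=\max_{1\le j\le k}K_j^{1/j}
 $$
 are finite. We show that the increasing sequence $R_k$ is bounded.

 Assume that $R_k\to\infty$. Choose $r>1$ and $\rho'$ with $r\rho<\rho'<1$, and
 put $G_x=\sum_{j\le k}g_{x,j}(z)w^j$. For $z\in P$ and $|w|\le\rho'/R_k$ we
 have
 \begin{equation}\label{small}
  |G_x(z,w)-g_{x,0}(z)|\le\sum_{j=1}^kK_jR_k^{-j}\rho'^{\,j}.
 \end{equation}
 The $j$-th term is at most $\rho'^{\,j}$ and tends to zero as $k\to\infty$.
 Hence the sum tends to zero.

 Fix $x$, and let $x'$ be a point with coordinates $(z',0)$, where $z'\in P$
 and $|z'_1|=1$. Consider the disc $\iota(\tau)=(z',\tau)$. By (b), in the
 coordinates attached to $x'$ it has the form
 $$
  \iota(\tau)=\bigl(O(\tau),\,a\tau+O(\tau^2)\bigr),\qquad|a|\le\rho .
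 $$
 Let $k$ be large, independently of $x$ and $x'$. Then $\iota$ maps the disc
 $|\tau|\le r/R_k$ into the region where \eqref{small} holds for $G_{x'}$. So
 $G_{x'}\circ\iota$ maps this disc into a small neighbourhood of $g(x')$ in
 $Z$, and therefore into the unit ball of the chart attached to $x$. Moreover
 $G_{x'}$ agrees with $\hat g_{x'}$ up to order $k$. Thus, in the chart
 attached to $x$, the $j$-th Taylor coefficient of $G_{x'}\circ\iota$ is
 $g_{x,j}(z')$ for $j\le k$. Cauchy's inequality gives
 $$
  |g_{x,j}(z')|\le(R_k/r)^j\qquad(1\le j\le k).
 $$
 By the maximum principle in $z_1$, the same bound holds on the whole of $P$.
 We get $R_k\le R_k/r$, which is absurd.

 Hence $K_j\le R^j$ for some $R$ and all $j\ge1$. The series $\hat g_x$
 therefore converge and are uniformly bounded on neighbourhoods of uniform
 size. By \ref{taylor}, $g$ extends holomorphically near each point of $M$. A
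 holomorphic germ is determined by its restriction to $M$, so the local
 extensions glue.
\end{proof}

\begin{say}\label{setting}
 We apply Claim \ref{convergence} to the map $x\mapsto T_xM\cap iT_xM$ from
 $M$ to the bundle of complex hyperplanes of $TX$. By the identity principle
 the extension is again a section, that is, a holomorphic field of hyperplanes
 on a connected neighbourhood $U$ of $M$. If a holomorphic $1$-form $\xi$
 defines it locally, then $\xi\wedge d\xi$ vanishes on $M$. By the identity
 principle again, the field is integrable. So the Levi foliation extends to a
 non-singular holomorphic foliation of $U$.

 In what follows $(z,w)$ denotes a holomorphic foliated chart, whose plaques
 are the level sets of $w$. In such a chart $M=\{y(w)=0\}$, where $y$ is a
 smooth real function with $dy\ne0$. The normal bundle of $M$ in $X$ is
 $i\nu$. We identify a tubular neighbourhood of $M$ with a neighbourhood of
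 the zero section and let $\delta$ be the norm. Then
 \begin{equation}\label{delta}
  \delta=|y(w)|\,e^{u(z,w)}
 \end{equation}
 with $u$ smooth. On each plaque of $M$ the function $u$ differs from
 $\log|\partial/\partial w|$ by a constant, so $\Delta u\le-c$ on $M$. We
 extend $\delta$ to a positive smooth function on $X\setminus M$, and we shrink
 $U$ so that $U=\{\delta<\eps_0\}$ for a small $\eps_0$.

 Fix a harmonic measure $m$. In a foliated chart we regard $\mu$ as a measure
 on the arc $\{y=0\}$. We normalize $h_t$ to be $1$ at the centre of the
 plaque. After shrinking the chart, Harnack's inequality and interior elliptic
 estimates bound $h_t$, $1/h_t$ and each derivative of $h_t$ uniformly in $t$.
 The local expressions
 $$
  T=\int h_t\,[w=t]\,d\mu(t)
 $$
 define a positive $(1,1)$-current on $X$, supported on $M$. Up to a constant,
 which we take to be $1$, we have $T\wedge\omega^{n-1}=m$. Moreover
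 \begin{equation}\label{harmonic}
  \ddbar T\wedge\omega^{n-2}=0,\qquad dT\ne0 .
 \end{equation}
 The first relation says that $m$ is harmonic. If the second failed, almost
 every $h_t$ would be constant and $M$ would have an invariant measure.
\end{say}

\begin{claim}\label{holder}
 There is $\kappa>0$ such that $\mu(I)\le C|I|^\kappa$ for every short
 transverse arc $I$.
\end{claim}

\begin{proof}
 The measure $h_t\,d\mu(t)$ on a transversal does not depend on the chart. We
 first check that it has no atoms. The mass of a point is an upper
 semi-continuous function on $M$ which is harmonic on the leaves. If it is not
 zero, it attains a positive maximum, and so it is a positive constant on some
 leaf. This leaf meets each box in finitely many plaques. It is therefore
 compact and defines an invariant measure, which is excluded.

 Passing to a double cover of $M$ if necessary, we choose a smooth vector
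 field on $M$ whose image in $\nu$ has norm one. For $x\in M$ and
 $0<s\le s_0$, let $F(x,s)$ be the mass of the arc of the flow of duration $s$
 starting at $x$. As there are no atoms, $F$ is continuous and tends to zero
 uniformly as $s\to0$.

 Take smooth coordinates $(p,t)$ in which the plaques are the level sets of
 $t$ and the flow lines are the level sets of $p$. For the arcs joining two
 fixed plaques $t_0<t_1$, both $s$ and $F$ become functions on the plaque
 $t_0$:
 $$
  s(p)=\int_{t_0}^{t_1}e^{\ell(p,t)}\,dt,\qquad
  F(p)=\int_{t_0}^{t_1}h_t(p)\,d\mu(t).
 $$
 We have $\log s=\log(t_1-t_0)+\ell(p,t_0)+O(s)$ in the $C^2$ norm with
 respect to $p$. The coefficients of the Laplacians of the plaques $t$ and
 $t_0$ differ by $O(s)$. Hence, for small $s_0$, on the plaque $t_0$
 $$
  |\nabla\log s|\le C,\qquad\Delta\log s\le-c/2,\qquad|\Delta F|\le Cs .
 $$

 Let $0<\kappa<1$ and $\eta>0$. If the function $(F-\eta)s^{-\kappa}$ on
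 $M\times(0,s_0]$ takes a positive value, it attains its maximum. If this
 happens at $s=s_0$, the maximum is bounded independently of $\eta$.
 Otherwise we vary $p$ as above. At the maximum
 $\nabla\log(F-\eta)=\kappa\nabla\log s$, and
 $$
  0\ge\Delta\log(F-\eta)-\kappa\Delta\log s
   \ge-\frac{Cs}{F-\eta}-C\kappa^2+\frac{c\kappa}{2}.
 $$
 Fix $\kappa$ with $C\kappa\le c/4$. Then $F-\eta\le4Cs/(c\kappa)$ at this
 point, and the maximum is again bounded independently of $\eta$. Letting
 $\eta\to0$, we obtain $F\le Cs^\kappa$.
\end{proof}

We write $H^1$ for the Sobolev space of forms whose coefficients and first
derivatives are square integrable, and $H^{-1}$ for its dual.

\begin{claim}\label{energy}
 The currents $T$ and $dT$ belong to $H^{-1}$. There are smooth real
 $(1,1)$-forms $T_\eps$, supported in a fixed compact subset of $U$, such that
 $T_\eps\wedge T_\eps=0$ and
 $$
  T_\eps\to T,\qquad\ddbar T_\eps\wedge\omega^{n-2}\to0\qquad
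  \text{in }H^{-1}\text{ as }\eps\to0 .
 $$
\end{claim}

\begin{proof}
 By Claim \ref{holder}, the logarithmic potential of $\mu$ in the $w$-plane is
 a locally bounded subharmonic function. So its gradient is locally square
 integrable, and $\int|f|\,d\mu\le C\|f\|_{H^1(\CC)}$ for test functions $f$
 supported in a fixed disc. We integrate this inequality with respect to $z$.
 It follows that the product of the Lebesgue measure in $z$, the measure $\mu$
 in $w$ and a bounded function with compact support lies in $H^{-1}$.

 Take a partition of unity $\chi_j$ near $M$ subordinate to foliated charts,
 and write $\chi_jT=\tau_j\,i\,dw_j\wedge d\bar w_j$. By the bounds on $h_t$,
 the distribution $\tau_j$ and all its derivatives in $z$ and $\bar z$ are
 products of the above kind. Only these derivatives occur in $d(\chi_jT)$ and
 $\partial\dbar(\chi_jT)$. This proves the first assertion.

 Let $\tau_{j,\eps}$ be the convolution of $\tau_j$ with a mollifier in the
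 $j$-th chart, and put $T_\eps=\sum\tau_{j,\eps}\,i\,dw_j\wedge d\bar w_j$. The
 forms $dw_j$ are proportional to each other, so $T_\eps\wedge T_\eps=0$.
 Convolution commutes with differentiation. Hence $T_\eps\to T$ and
 $\partial\dbar T_\eps\to\partial\dbar T$ in $H^{-1}$, and we conclude by
 \eqref{harmonic}.
\end{proof}

\begin{claim}\label{key}
 Let $Y$ be a connected projective manifold and $\pi\colon Y\to X$ a
 surjective generically finite morphism of degree $e$. Assume that a connected
 component $U_1$ of $\pi^{-1}(U)$ is mapped isomorphically onto $U$. Then
 $e=1$.
\end{claim}

\begin{proof}
 Let $a$ be the function on $\pi^{-1}(U)$ which equals $e-1$ on $U_1$ and $-1$
 elsewhere. Its sum over a general fibre is zero. Choose a K\"ahler form
 $\omega_Y$ on $Y$. For $0\le s\le1$ and a real function $f\in C^\infty(Y)$
 put
 $$
  \omega_s=\pi^*\omega+s\,\omega_Y,\qquad
  E_s(f)=\int_Yi\partial f\wedge\dbar f\wedge\omega_s^{n-1}.
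 $$
 Note that $E_0\le E_s$. We first prove that
 \begin{equation}\label{push}
  \Bigl|\int_Yf\,a\,\pi^*\Psi\Bigr|\le C\,\|\Psi\|_{H^{-1}}\,E_0(f)^{1/2}
 \end{equation}
 for every smooth form $\Psi$ of top degree supported in a fixed compact
 subset of $U$.

 Let $B\subset X$ be a proper algebraic subset outside which $\pi$ is a finite
 \'etale covering, and let $F$ be the sum of $af$ over the fibres. It is a
 bounded smooth function on $U\setminus B$ with
 $\|dF\|_{L^2}^2\le CE_0(f)$. Since $B$ has real codimension at least two,
 $F\in H^1(U)$. Take a small ball $V\Subset U\setminus B$ and its preimages
 $V_1,\dots,V_e$. The mean of $F$ on $V$ is a linear combination of the means
 of $f$ on the $V_j$, with coefficients of sum zero. All the $V_j$ lie in one
 connected, smoothly bounded and relatively compact domain of
 $Y\setminus\pi^{-1}(B)$. By the Poincar\'e inequality on this domain, the
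 mean of $F$ on $V$ is at most $CE_0(f)^{1/2}$ in absolute value. The
 Poincar\'e inequality on $U$ now gives $\|F\|_{H^1(U)}\le CE_0(f)^{1/2}$. The
 integral in \eqref{push} equals $\int_UF\Psi$, so \eqref{push} follows.

 The form $\gamma=a\,\pi^*T_\eps$ is smooth on $Y$. It satisfies
 $\gamma\wedge\gamma=0$ and $\int_Y\gamma\wedge\omega_0^{n-1}=0$. For $s>0$ we
 can therefore solve the Poisson equation
 $$
  \ddbar f\wedge\omega_s^{n-1}=\gamma\wedge\omega_0^{n-1}.
 $$
 By \eqref{push} and Claim \ref{energy},
 $$
  E_s(f)=-\int_Yf\,\gamma\wedge\omega_0^{n-1}\le CE_s(f)^{1/2}.
 $$
 Thus $E_s(f)\le C$, independently of $\eps$ and $s$. Put
 $\theta=\gamma-\ddbar f$. The pointwise identity behind the Hodge index
 theorem gives
 \begin{equation}\label{index}
  \int_Y|\theta|^2\,\omega_s^n=\int_Y(\mathrm{tr}\,\theta)^2\,\omega_s^n
   -n(n-1)\int_Y\theta^2\wedge\omega_s^{n-2},
 \end{equation}
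 where the norm and the trace are taken with respect to $\omega_s$. By the
 choice of $f$,
 $$
  \mathrm{tr}\,\theta
  =n\,\gamma\wedge(\omega_s^{n-1}-\omega_0^{n-1})/\omega_s^n .
 $$
 By $\gamma\wedge\gamma=0$ and Stokes' theorem,
 \begin{equation}\label{square}
 \begin{split}
  \int_Y\theta^2\wedge\omega_s^{n-2}
  ={}&-2\int_Yf\,\ddbar\gamma\wedge\omega_0^{n-2}\\
   &+2\int_Yi\partial\gamma\wedge\dbar f\wedge
     (\omega_s^{n-2}-\omega_0^{n-2}).
 \end{split}
 \end{equation}

 Fix $\eps$ and let $s\to0$. Since $\pi^*\omega\le\omega_s$, the pointwise
 $\omega_s$-norms of $\gamma$, $\partial\gamma$ and $\omega_s^k-\omega_0^k$
 are bounded independently of $s$. The last of these tends to zero outside
 $\pi^{-1}(B)$. By dominated convergence, the first term on the right of
 \eqref{index} tends to zero. So does the last term of \eqref{square}, by the
 Cauchy--Schwarz inequality and $E_s(f)\le C$. We estimate the remaining term
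 by \eqref{push} and find
 $$
  \limsup_{s\to0}\int_Y|\theta|^2\,\omega_s^n
  \le C\,\|\ddbar T_\eps\wedge\omega^{n-2}\|_{H^{-1}} .
 $$
 The right hand side tends to zero with $\eps$. So we can choose $s=s(\eps)$
 such that $\theta\to0$ in $L^2_{\mathrm{loc}}(U_1)$. On $U_1\cong U$ we have
 $d\theta=(e-1)\,dT_\eps$. In the limit $(e-1)\,dT=0$, and $e=1$ by
 \eqref{harmonic}.
\end{proof}

\begin{claim}\label{global}
 Every meromorphic function on $U$ is the restriction of a rational function
 on $X$. The Levi foliation extends to a foliation $(N,\xi)$ of $X$.
\end{claim}

\begin{proof}
 We use the following theorem of Andreotti \cite{andreotti}. Suppose that a
 connected complex manifold of dimension $n$ contains a non-empty relatively
 compact open set with smooth boundary, whose Levi form has a negative
 eigenvalue at every boundary point. Then the field of meromorphic functions
 of the manifold has transcendence degree at most $n$.

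 The subset $\{\delta<\eps\}$ of $U$ has this property for small $\eps$.
 Indeed, $\Delta u\le-c$ on $M$ in \eqref{delta}. So at every point near $M$
 there is a unit vector $\zeta$ in the $z$-directions on which the Levi form of
 $u$ is less than a fixed negative constant. By \eqref{delta}, there is a
 vector $(\zeta,\zeta')$ with $\zeta'=O(\eps)$ in the complex tangent space of
 $\{\delta=\eps\}$. On this vector the Levi form of $\log|y|$ equals
 $$
  \bigl(y_{w\bar w}/y-|y_w|^2/y^2\bigr)\,|\zeta'|^2\le C\eps .
 $$
 Hence the Levi form of $\log\delta$ is negative on it.

 Consequently a meromorphic function $g$ on $U$ is algebraic over $\CC(X)$.
 Let $Y'\to X$ be the normalization of $X$ in the field $\CC(X)(g)$. The
 function $g$ defines a holomorphic section of $Y'\to X$ over the complement
 of a proper analytic subset of $U$. Since $Y'\to X$ is finite, the section is
 locally bounded and extends to $U$. Its image is a closed analytic subset of
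 dimension $n$ in the preimage of $U$. As $Y'$ is normal, the image is a
 connected component. We apply Claim \ref{key} to a projective resolution of
 $Y'$ which is an isomorphism over the smooth locus, and obtain $g\in\CC(X)$.

 Let $x_1,\dots,x_n$ be a transcendence basis of $\CC(X)$. After renumbering,
 the foliation of $U$ is defined by a form $dx_1+\sum_{j\ge2}g_j\,dx_j$ with
 $g_j$ meromorphic on $U$. This form is rational and integrable. The saturated
 subsheaf $N^*\subset\Omega^1_X$ which it generates is invertible and coincides
 on $U$ with the conormal bundle of the foliation. The inclusion is the
 required section $\xi$.
\end{proof}

\begin{say}\label{curvature}
 Choose a smooth Hermitian metric on $N$. For local frames $\epsilon_j$ of $N$
 write $\xi=\xi_j\otimes\epsilon_j$ and $|\epsilon_j|^2=e^{-\varphi_j}$. The
 form $\Theta=\ddbar\varphi_j$ represents $2\pi c_1(N)$. Near $M$ we use
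 foliated charts and the frames for which $\xi_j=dw_j$. There the differences
 $\varphi_j-\varphi_k$ are locally constant on the leaves. With a partition of
 unity $\chi_j$ near $M$ as before, put
 $$
  b=\sum_j\chi_j\,\dbar\varphi_j .
 $$
 This is a smooth $(0,1)$-form on $X$. Near $M$, its restriction to the leaves
 equals that of $\dbar\varphi_j$. So on these leaves $\dbar b$ vanishes and
 $i\partial b$ equals $\Theta$. In other words $\bar\xi\wedge\dbar b=0$ near
 $M$, and
 \begin{equation}\label{positive}
  \langle T,i\partial b\wedge\omega^{n-2}\rangle
  =\langle T,\Theta\wedge\omega^{n-2}\rangle=-2\lambda(m)>0 .
 \end{equation}
 By \eqref{harmonic} and the $\partial\dbar$-lemma, this implies
 $c_1(N)\ne0$.

 We also fix cut-off functions $\psi_\eps=\psi(\delta/\eps)$, where $\psi$ is
 smooth, $\psi=0$ on $[0,1]$ and $\psi=1$ on $[2,\infty)$.
\end{say}

\begin{claim}\label{form}
 There is a non-zero closed square integrable holomorphic $2$-form $v$ on
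 $X\setminus M$ such that $\xi\wedge v=0$.
\end{claim}

\begin{proof}
 By \eqref{delta}, near $M$ we have
 $$
  -\ddbar\log\delta
  =\bigl(|y_w|^2/y^2-y_{w\bar w}/y\bigr)\,i\,dw\wedge d\bar w-\ddbar u .
 $$
 Hence, for a large constant $A$, the form
 $\hat\omega=A\omega-\ddbar\log\delta$ is a K\"ahler form on $X\setminus M$
 which is comparable near $M$ to $\omega+\delta^{-2}\,i\,dw\wedge d\bar w$. It
 is complete, because the exhaustion $-\log\delta$ has bounded gradient. Its
 volume form is comparable to $\delta^{-2}\omega^n$. The $\hat\omega$-norms of
 $d\bar z_j\wedge d\bar z_k$ and $d\bar z_j\wedge d\bar w$ are comparable to
 $1$ and $\delta$ respectively. Thus for a $(0,2)$-form $\phi$
 \begin{equation}\label{norm}
  \|\phi\|^2_{L^2(\hat\omega)}\asymp
  \int_{X\setminus M}\bigl(|\phi|^2+\delta^{-2}|\bar\xi\wedge\phi|^2\bigr)\,
  \omega^n ,
 \end{equation}
 where the norms on the right are taken with respect to $\omega$.

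 By \ref{curvature}, the form $\dbar b$ lies in $L^2(\hat\omega)$. Let $\bar v$
 be its component orthogonal to all the forms $\dbar b'$, where $b'$ is a smooth
 $(0,1)$-form with compact support in $X\setminus M$. Then $\bar v$ is
 $\dbar$-closed and $\dbar^*$-closed, so it is smooth and harmonic. A square
 integrable harmonic form on a complete K\"ahler manifold is $d$-closed (see
 \cite[Chapter VIII, \S3]{demailly}). Therefore $v$ is a closed holomorphic
 $2$-form.

 Assume that $v=0$. By \eqref{norm} there are forms $b_k$ with compact support
 in $X\setminus M$ such that $\dbar(b-b_k)\to0$ in $L^2(X,\omega)$. We take
 the Hodge decomposition on the compact manifold $X$:
 $$
  b-b_k=\dbar f_k+c_k+r_k,\qquad r_k=\dbar^*G\,\dbar(b-b_k).
 $$
 Here $G$ is the Green operator and $c_k$ is harmonic, hence closed. By the
 elliptic estimate, $r_k\to0$ in $H^1$. The form $b_k$ vanishes near the
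 support of $T$, and $f_k$ contributes nothing by \eqref{harmonic}. So
 $$
  \langle T,i\partial b\wedge\omega^{n-2}\rangle
  =\langle T,i\partial r_k\wedge\omega^{n-2}\rangle
  =-\langle\partial T,ir_k\wedge\omega^{n-2}\rangle .
 $$
 The right hand side tends to zero, since $\partial T\in H^{-1}$ by Claim
 \ref{energy}. This contradicts \eqref{positive}. Hence $v\ne0$.

 By \eqref{norm}, both $v$ and $\delta^{-1}\xi\wedge v$ are square integrable
 for $\omega$. We have $|d\psi_\eps|\le C/\delta$, with support in
 $\{\delta\le2\eps\}$. Thus $\dbar(\psi_\eps\,\xi\wedge v)\to0$ in $L^2$, and
 $\xi\wedge v$ extends to a holomorphic section of $\Omega^3_X\otimes N$ on
 $X$. This section vanishes on $M$, because $\delta^{-2}$ is not integrable
 near any point of $M$. Hence it is zero.
\end{proof}

\begin{claim}\label{product}
 The form $S=v\wedge\bar v$ defines a non-zero closed positive current on $X$,
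 and $c_1(N)\cup\{S\}=0$.
\end{claim}

\begin{proof}
 The coefficients of $S$ are integrable. Since $\xi\wedge v=0$, the form $v$ is
 decomposable at every point, so $S$ is positive. By \eqref{delta} and
 $dw\wedge v=0$, we have $\partial\log\delta\wedge v=\partial u\wedge v$ near
 $M$. Hence $|\partial\psi_\eps\wedge v|\le C|v|$, and
 \begin{equation}\label{cutoff}
  \partial\psi_\eps\wedge v\to0\quad\text{in }L^2 .
 \end{equation}
 It follows that $d(\psi_\eps S)\to0$ in $L^1$, so $S$ is closed on $X$.

 Outside the zero set of $\xi$, we can write locally
 $d\xi_j=\beta_j\wedge\xi_j$ with a holomorphic $1$-form $\beta_j$, unique
 modulo $\xi_j$. Since $\xi\wedge v=0$, the holomorphic $3$-form
 $\beta_j\wedge v$ is well defined. It extends across the zero set of $\xi$ by
 Hartogs' theorem. If $\xi_j=g\,\xi_k$, then
 $$
  \partial\varphi_j=\partial\varphi_k+dg/g,\qquad
  \beta_j\equiv\beta_k+dg/g\pmod{\xi_j}.
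 $$
 Therefore
 $$
  \sigma=(\partial\varphi_j-\beta_j)\wedge v
 $$
 is a globally defined smooth $(3,0)$-form on $X\setminus M$, and
 $\dbar\sigma=i\Theta\wedge v$. Near $M$ we can take $\xi_j=dw_j$ and
 $\beta_j=0$, so $\sigma$ is square integrable.

 Let $\Phi$ be a smooth closed $(n-3,n-3)$-form on $X$. We apply Stokes'
 theorem to the $(n,n-1)$-form $\psi_\eps\,\sigma\wedge\bar v\wedge\Phi$. As
 $\bar v$ is closed, we get
 $$
  i\int_X\psi_\eps\,\Theta\wedge S\wedge\Phi
  =-\int_X\dbar\psi_\eps\wedge\sigma\wedge\bar v\wedge\Phi .
 $$
 The right hand side tends to zero by the conjugate of \eqref{cutoff}. Thus
 the class $c_1(N)\cup\{S\}\in H^{3,3}(X)$ is orthogonal to
 $H^{n-3,n-3}(X)$, and it vanishes by duality.
\end{proof}

\begin{say}
\begin{proof}[Proof of Theorem \ref{main}]
 The case where $M$ has an invariant measure was treated in \ref{invariant}.
 Otherwise Claim \ref{global} provides the foliation $(N,\xi)$, and
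 $\alpha=c_1(N)$ is non-zero by \ref{curvature}. Claims \ref{form} and
 \ref{product} provide $v$ and $S$.
\end{proof}
\end{say}

\begin{say}
\begin{proof}[Proof of Corollary \ref{nonexistence}]
 Let $M$ be a Levi-flat hypersurface of $X$, and take $\alpha$ and $S$ as in
 Theorem \ref{main}. For every K\"ahler class $\omega$ we have
 $\{S\}\cdot\omega^{n-2}>0$. Hence $\alpha$ is not a real multiple of a
 K\"ahler class. This proves (1). It also proves (2), because $\alpha$ is the
 class of a line bundle when $M$ has no invariant measure.

 Let $X$ be irreducible symplectic of dimension $2k\ge6$, and let $q$ be its
 Beauville--Bogomolov--Fujiki form. This is a non-degenerate quadratic form on
 $H^2(X,\CC)$ \cite[Th\'eor\`eme 5]{beauville}, and $q(\beta)=0$ implies
 $\beta^{k+1}=0$ by a theorem of Verbitsky and Bogomolov \cite{bogomolov}.
 Consider the polynomial
 $$
  p(\beta)=\{S\}\cdot\beta^{2k-2},\qquad\beta\in H^2(X,\CC).
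 $$
 Since $2k-2\ge k+1$, it vanishes on the quadric $q=0$. Since
 $\alpha\cup\{S\}=0$, it is constant on each line $\beta+\CC\alpha$. Such a
 line meets the quadric whenever $q(\alpha,\beta)\ne0$, which is the case for
 general $\beta$. Hence $p$ is identically zero. This is impossible, as
 $p(\omega)>0$.
\end{proof}
\end{say}

\end{document}
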